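\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amscd}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{Thm}{Theorem}
\newtheorem{Lemma}{Lemma}
\newtheorem{Corollary}{Corollary}
\theoremstyle{definition}
\newtheorem*{Definition}{Definition}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\grk}{\operatorname{grk}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\RR}{\mathbb R}
\newcommand{\ul}{\underline}
\newcommand{\ol}{\overline}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\hD}{\widehat\Delta}
\newcommand{\hN}{\widehat\nabla}
\newcommand{\bb}{{\bullet\bullet}}

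\begin{document}

\title[Koszul duality for all Coxeter groups]{Koszul duality of translation and Zuckerman functors for all Coxeter groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct the parabolic--singular Koszul duality for every Coxeter group and every pair of standard parabolic subgroups, finite or not, over a noetherian domain. We show that it interchanges the translation and Zuckerman functors. Over the real numbers we prove that the algebras involved are Koszul. As a consequence, the spherical parabolic Kazhdan--Lusztig polynomials of any Coxeter group have nonnegative coefficients.
\end{abstract}

\maketitle

\section{Introduction}

Beilinson, Ginzburg and Soergel \cite{BGS} showed that the singular and the parabolic blocks of category $\cO$ are Koszul dual. Backelin \cite{Ba} extended this to blocks that are both singular and parabolic. Ryom-Hansen \cite{RH} then proved that the duality turns translation onto a wall into a derived Zuckerman functor. Mazorchuk, Ovsienko and Stroppel \cite{MOS} gave a second proof, and Maksimau \cite{Mak} treated affine type A using the duality of \cite{SVV}.

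The duality itself is known more widely. Bezrukavnikov and Yun \cite{BY} obtained it for Kac--Moody groups in characteristic zero, with parabolic subgroups of finite type. Achar, Makisumi, Riche and Williamson \cite{AMRW} obtained a modular version, with one parabolic subgroup of finite type and with $2$ invertible. Makisumi \cite{Ma} treated finite Coxeter groups. Riche and Vay \cite{RV} treated general Coxeter groups over a field, under technical hypotheses, one of which concerns subgroups of type $H_3$. These last two papers deal with the regular block, and the lack of a parabolic duality in all characteristics is noted in \cite[\S5]{Bai}.

In this paper we prove the theorem of \cite{RH} without these restrictions. To a realization of a Coxeter system $(W,S)$ and any subsets $I,J\subset S$ we attach a triangulated category $\cD_I^J$. For a Weyl group and complex coefficients it is the graded derived category of the block of singular type $I$ and parabolic type $J$. Theorem~\ref{main} identifies $\cD_I^J$ with the category for the dual realization in which $I$ and $J$ are exchanged. This one family of equivalences turns every translation functor into a Zuckerman functor, and every Zuckerman functor into a translation functor. The groups $W$, $W_I$, $W_J$ may be infinite and non-crystallographic, and the coefficients may be $\mathbb Z$ or a field of any characteristic. We assume only the conditions under which Abe \cite{A1} constructs the two Hecke categories, and we use no earlier form of the duality.

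We then show that over $\RR$ the underlying algebras are Koszul. For finite $W$ we bring the duality into its classical form, which takes simple modules to projectives and contains the theorem of \cite{RH}. For the Koszul property we need Soergel's conjecture for $W/W_I$ with $W_I$ infinite, which we prove by adapting the method of Elias and Williamson \cite{EW}. It follows that Deodhar's polynomials $P^{I,-1}_{y,x}$ always have nonnegative coefficients. This was known for finite $W_I$ \cite{EW} and for symmetrizable Kac--Moody Weyl groups \cite{KT}, and the general case is listed as open in \cite[\S1]{Br}. The polynomials $P^{I,q}_{y,x}$ were treated in \cite{LW2}.

\section{Preliminaries}

In this section we define the categories and compute the morphisms between their standard and costandard objects.

Let $(W,S)$ be a Coxeter system with $S$ finite, and let $k$ be a noetherian domain. Let $V$ be a free $k$-module of finite rank on which $W$ acts by $s(\eta)=\eta-\la\alpha_s,\eta\ra\alpha_s^\vee$. Here $\alpha_s\in V^*$ and $\alpha_s^\vee\in V$ are surjective as linear forms, and $\la\alpha_s,\alpha_s^\vee\ra=2$. Put $R=\Sym(V^*)$, with $V^*$ in degree $2$, and let $Q$ be its fraction field. Our shift is $M(1)^i=M^{i+1}$.

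Given $s$, choose $\varpi\in V^*$ with $\la\varpi,\alpha_s^\vee\ra=1$. The bimodule $B_s=R\otimes_{R^s}R(1)$ has the maps
$$\mu:B_s\to R(1),\quad a\otimes b\mapsto ab,\qquad\qquad c:R(-1)\to B_s,\quad 1\mapsto\varpi\otimes1-1\otimes s\varpi .$$
If superscripts $l,r$ denote left and right multiplication, then
\begin{equation}\label{cmu}
\mu c=\alpha_s,\qquad \xi^l-(s\xi)^r=\la\xi,\alpha_s^\vee\ra\,c\mu\quad\text{on }B_s\qquad(\xi\in V^*).
\end{equation}
We write tensor products over $R$ as juxtaposition. The bimodule $B_s$ is self-adjoint with unit $\delta c$, where $\delta:B_s\to B_sB_s$ is $a\otimes b\mapsto a\otimes1\otimes b$. For a word $\ul w=(s_1,\dots,s_n)$ put $B_{\ul w}=B_{s_1}\cdots B_{s_n}$ and $1_{\ul w}=1\otimes\cdots\otimes1$.

The space $Q\otimes_RB_s$ is the sum of two lines, on which $\xi^r=\xi^l$ and $\xi^r=(s\xi)^l$ respectively. We label them $e$ and $s$. Multiplying labels gives a decomposition $Q\otimes_RB=\bigoplus_{x\in W}B_Q^x$ for every $B=B_{\ul w}$.

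\begin{Definition}
Let $I,J\subset S$. The objects of $\cS_I$ are the finite direct sums of the $B_{\ul w}(m)$. Its morphisms are the graded left $R$-linear maps that preserve $\bigoplus_{x\in p}B_Q^x$ for each $p\in W/W_I$. Let $\cP_I^J$ be the quotient of $\cS_I$ by the ideal generated by the left action of $R_+$ and by the identities of the objects $B_sM$ with $s\in J$. Put $\cD_I^J=K^b(\cP_I^J)$. For $I\subset I_1$ and $J\subset J_1$, the evident functors
$$T:\cD_I^J\to\cD_{I_1}^J,\qquad \tau:\cD_I^J\to\cD_I^{J_1}$$
are the \emph{translation functor} and the \emph{Zuckerman functor}.
\end{Definition}

The category $\cS=\cS_\emptyset$ is Abe's monoidal Hecke category \cite{A1}, and it acts on $\cS_I$ from the left. For a Weyl group and $k=\mathbb C$, Soergel's theory \cite{So1} identifies the Karoubi envelope of $\cP_I^\emptyset$ with the graded projectives of a singular block, and $T$ with translation onto the wall, up to shift. Passing to $\cP_I^J$ kills the projective covers of the simple modules outside the parabolic category. So $\tau$ is the derived truncation functor of \cite{RH}.

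\medskip
\emph{Throughout we assume, for both $V$ and $V^*$, that if $st$ has finite order $m$, then there is a morphism $B_sB_t\cdots\to B_tB_s\cdots$ ($m$ factors on each side) in $\cS$ preserving $1\otimes\cdots\otimes1$.}
\medskip

This is \cite[Assumption 3.2]{A1}. By the main theorem of \cite{A2}, it holds if the two-colored quantum binomial coefficients $\genfrac{[}{]}{0pt}{}{m}{j}$, $0<j<m$, vanish. That is the case for realizations coming from a Kac--Moody root datum, and for the real realizations of Section~5; see \cite[\S2.1]{RV}.

For $Y\subset W$ put $\Gamma_YB=B\cap\bigoplus_{x\in Y}B_Q^x$. We call $Y$ \emph{lower} if it is closed downwards in the Bruhat order. The first lemma is a form of Libedinsky's light leaves basis; compare \cite[\S3]{A1}.

\begin{Lemma}\label{basis}
Each $B=B_{\ul w}$ has a homogeneous left $R$-basis, with elements labelled by $W$, such that for every lower $Y$ the elements with label in $Y$ span $\Gamma_YB$.
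\end{Lemma}

\begin{proof}
We construct a basis in which the label $x$ occurs $\dim B_Q^x$ times, and each element with label $x$ is $b=f(1_{\ul x})$ for a reduced word $\ul x$ of $x$ and a homogeneous morphism $f:B_{\ul x}\to B$. This suffices, since the elements with label in $Y$ then lie in $\Gamma_YB$ and span a direct summand of $B$ of the same rank.

We pass from $B$ to $BB_s=(B\otimes1)\oplus(B\otimes s\varpi)$. If $xs>x$, replace $b$ by $(f\otimes1)(1_{\ul xs})$ and $(f\otimes c)(1_{\ul x})$. If $xs<x$, our assumption allows us to take $\ul x=\ul ys$. We then replace $b$ by $(f\otimes1)(1\otimes\delta)(1_{\ul x})$ and $(f\otimes1)(1\otimes\delta c)(1_{\ul y})$. In both cases the new labels are $x$ and $xs$, the first new element is $b\otimes1$, and the second is $-b\otimes s\varpi$ modulo $B\otimes1$.
\end{proof}

So $E_x(B)=\Gamma_YB/\Gamma_{Y\setminus x}B$ is free, and it does not depend on the lower set $Y$ in which $x$ is maximal. We apply $E_x$ to complexes term by term.

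Consider the mutually inverse Rouquier complexes $\Delta_s=[B_s\xrightarrow{\mu}R(1)]$ and $\nabla_s=[R(-1)\xrightarrow{c}B_s]$, with $B_s$ in degree $0$. They sit in triangles
\begin{equation}\label{tri}
\Delta_s\to B_s\to R(1)\to,\qquad R(-1)\to B_s\to\nabla_s\to .
\end{equation}
Let $\Delta_x$ and $\nabla_x$ be their products along a reduced word $\ul x$ of $x$, and let $\varphi_x$ be the composite $\Delta_x\to B_{\ul x}\to\nabla_x$. We write
$$\la1\ra=[1](-1),\qquad \Hom^\bullet(X,Y)=\bigoplus_m\Hom(X,Y(m)),\qquad \Hom^\bb(X,Y)=\bigoplus_n\Hom^\bullet(X,Y[n]).$$
Let $W^I$ and ${}^JW$ be the sets of minimal representatives of $W/W_I$ and $W_J\backslash W$. For $s\in I$ we have $B_s=R(1\otimes1)\oplus Rc(1)\cong R(1)\oplus R(-1)$ in $\cS_I$. Cancelling contractible summands, respectively the terms $B_sM$ with $s\in J$, gives
\begin{align}
\Delta_x\Delta_u&\cong\Delta_x(-\ell(u)),& \nabla_x\nabla_u&\cong\nabla_x(\ell(u))&&\text{in }K^b(\cS_I),\ u\in W_I,\label{redI}\\
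\Delta_u\Delta_x&\cong\Delta_x\la-\ell(u)\ra,& \nabla_u\nabla_x&\cong\nabla_x\la\ell(u)\ra&&\text{in }\cD_I^J,\ u\in W_J.\label{redJ}
\end{align}

For $I=\emptyset$ the next lemma is Rouquier's formula, proved for other models of $\cS$ in \cite{LW1,ARV}. Our argument follows \cite{LW1}.

\begin{Lemma}\label{rouq}
Up to isomorphism, $\Delta_x$ and $\nabla_x$ do not depend on the reduced word. For $x,y\in W^I$, the module $\Hom^\bb(\Delta_x,\nabla_y)$ in $K^b(\cS_I)$ is zero if $x\ne y$, and is free over $R$ on $\varphi_x$ if $x=y$.
\end{Lemma}

\begin{proof}
Let $x<xs$. The sets $Y=\{w\le xs\}$ and $Y_0=Y\setminus\{x,xs\}$ are lower and stable under right multiplication by $s$. Put $F=\Gamma_Y/\Gamma_{Y_0}$. Then $0\to E_x\to F\to E_{xs}\to0$ is exact, and $F(BB_s)=F(B)\otimes_{R^s}R(1)$.

On $F(B)$ we have $a^r=(xa)^l$ for $a\in R^s$. So the part of $F(BB_s)$ supported at $x$ consists of the elements $x(\varpi)b\otimes1-b\otimes s\varpi$ with $b\in F(B)$. This gives natural isomorphisms
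$$E_x(BB_s)\cong F(B)(-1),\qquad E_{xs}(BB_s)\cong F(B)(1).$$
Under the first, $1\otimes c$ becomes the inclusion $E_x\subset F$. For a complex $X$ we thus get a natural quasi-isomorphism $E_x(X\nabla_s)\to E_{xs}(X)(-1)$. Since $\Hom^\bullet(R,B)=E_e(B)$, iteration gives
\begin{equation}\label{corep}
\Hom^\bb_{K^b(\cS)}(\Delta_x,X)\cong H^\bullet(E_xX)(-\ell(x)).
\end{equation}
By Yoneda's lemma $\Delta_x$ is independent of the reduced word, and so is its inverse $\nabla_{x^{-1}}$.

We claim that $E_w(\nabla_y)$ is acyclic for $w\ne y$. Write $y=zs>z$, and let $x<xs$ be any pair. By induction $E_{xs}(\nabla_z)$ is acyclic, hence so is $E_x(\nabla_y)$. If $x\neq z$ then $F(\nabla_z)$ is acyclic too, hence so is $E_{xs}(\nabla_y)$. This proves the claim. Moreover $E_x(\varphi_x)$ is the identity of $E_x(B_{\ul x})\cong R(\ell(x))$, and $\End^\bb(\Delta_x)=R$. The case $I=\emptyset$ follows.

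In general, the morphisms in question are computed by $\Gamma_{W_I}(\nabla_{x^{-1}}\nabla_y)$. This complex is filtered by the $E_u(\nabla_{x^{-1}}\nabla_y)$ with $u\in W_I$. By \eqref{corep} these compute $\Hom^\bb_{K^b(\cS)}(\Delta_{xu},\nabla_y)$ up to shift, so only $u=e$, $x=y$ contributes.
\end{proof}

The object $B_s$ is the cone of a generator of $\Hom(R\la-1\ra,\Delta_s)\cong k$. Hence, for invertible $X\in K^b(\cS)$,
\begin{equation}\label{conj}
X\Delta_s\cong\Delta_tX\quad\Longrightarrow\quad XB_s\cong B_tX .
\end{equation}
This applies to $X=\Delta_x$ and $X=\nabla_x$ when $xs=tx>x$.

We say that an object is \emph{filtered} by a list of objects if it is an iterated extension of them. The next lemma lifts the hybrid basis of \cite{GrH}; compare also \cite{XZ}.

\begin{Lemma}\label{hybrid}
In $K^b(\cS)$, each $B_{\ul w}$ is filtered by objects $B_{\ul u}\Delta_x(m)$, where $\ul u$ is a word in $J$ and $x\in{}^JW$. It is also filtered by the objects $B_{\ul u}\nabla_x(-m)$, for the same list of triples $(\ul u,x,m)$.
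\end{Lemma}

\begin{proof}
Multiply on the right by one $B_s$ at a time. If $xs\notin{}^JW$, then $xs=tx>x$ with $t\in J$, and we use \eqref{conj}. Otherwise \eqref{tri} filters $\Delta_xB_s$ by $\Delta_{xs}$ and $\Delta_x(\pm1)$, and $\nabla_xB_s$ by $\nabla_{xs}$ and $\nabla_x(\mp1)$. The upper sign applies if $xs>x$.
\end{proof}

Let $\Lambda_I^J$ be the set of $x\in{}^JW\cap W^I$ with $W_J\cap xW_Ix^{-1}=\{e\}$. For any other $x\in{}^JW\cap W^I$, Kilmoyer's theorem gives $t\in J$ and $s\in I$ with $tx=xs$. Then in $K^b(\cS_I)$
\begin{equation}\label{nonreg}
B_t\Delta_x\cong\Delta_x(1)\oplus\Delta_x(-1),\qquad B_t\nabla_x\cong\nabla_x(1)\oplus\nabla_x(-1),
\end{equation}
so $\Delta_x$ and $\nabla_x$ vanish in $\cD_I^J$. By Lemma~\ref{hybrid} and \eqref{redI}, every object of $\cP_I^J$ is therefore filtered by objects $\Delta_x(m)$, and also by objects $\nabla_x(m)$, with $x\in\Lambda_I^J$.

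\begin{Lemma}\label{orth}
For $x,y\in\Lambda_I^J$, the module $\Hom^\bb(\Delta_x,\nabla_y)$ in $\cD_I^J$ is zero if $x\neq y$, and is free over $k$ on $\varphi_x$ if $x=y$.
\end{Lemma}

\begin{proof}
By adjunction, every morphism $M\to B_sN$ in $\cS_I$ factors through $c\otimes1:M\to B_sM(1)$. In particular, a composite $R\to B_sN\to R$ in $\cS$ is a multiple of $\alpha_s$. So there is a functor $\varepsilon$ from $\cS$ to graded $k$-modules with $\varepsilon(R)=k$ and $\varepsilon(B_{\ul w})=0$ for all nonempty words $\ul w$.

Let $\cA\subset\cS$ be the graded category of the $B_{\ul u}$, where $\ul u$ is a word in $J$. For $M,N\in\cS_I$ consider the right $\cA$-module $G_{M,N}(A)=\Hom^\bullet(AM,N)$, and put
$$\mathbb H(M,N)=G_{M,N}\otimes^L_\cA\varepsilon .$$
We compute this with a fixed projective resolution of $\varepsilon$, so that $\mathbb H$ extends to bounded complexes and is triangulated in each variable. For $M,N\in\cS_I$, the first paragraph shows that $H^0\mathbb H(M,N)=\Hom^\bullet_{\cP_I^J}(M,N)$. Hence there is a natural map from $\mathbb H$ to the Hom complex over $\cP_I^J$.

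Let $s\in J$. The exact functor $G\mapsto G(-B_s)$ on right $\cA$-modules takes the module represented by $A$ to the one represented by $AB_s$, and $\varepsilon(AB_s)=0$. So $\mathbb H(B_sM,N)$ is acyclic. Using $G(B_s-)$ we see that $\mathbb H(M,B_sN)$ is acyclic too.

Now let $x,y\in{}^JW\cap W^I$. By \eqref{nonreg}, $\mathbb H(\Delta_x,\nabla_y)$ is acyclic unless $x,y\in\Lambda_I^J$. Every $A\in\cA$ is filtered by objects $\Delta_u(m)$ with $u\in W_J$, and $\Delta_u\Delta_x=\Delta_{ux}$. So for $x\ne y$ the complex $G_{\Delta_x,\nabla_y}$ is acyclic, by Lemma~\ref{rouq} and \eqref{redI}. For $x=y\in\Lambda_I^J$, the map
$$\Hom^\bullet(A,R)\to G_{\Delta_x,\nabla_x}(A),\qquad f\mapsto f\otimes\varphi_x,$$
is a quasi-isomorphism, because it is one when $A$ is replaced by any $\Delta_u$. Thus $\mathbb H(\Delta_x,\nabla_x)\simeq\varepsilon(R)=k$, generated by $\varphi_x$.

By Lemma~\ref{hybrid} and \eqref{redI}, it follows that $\mathbb H(M,N)$ has cohomology only in degree $0$ for $M,N\in\cS_I$. So the natural map is a quasi-isomorphism for such $M,N$, and hence for all bounded complexes.
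\end{proof}

In particular the modules $\Hom^\bullet$ in $\cP_I^J$ are free of finite rank over $k$. For $I=\emptyset$, compare the antispherical bases of \cite{LW2,Ha}.

\section{Koszul duality}

In this section we construct the duality for $I=\emptyset$. As in \cite{BY,AMRW,RV}, we deform the tilting objects and compute their morphisms with a functor to dual bimodules. We use curved complexes for this. The complexes $\hD_s,\hN_s$ below come from Gorsky and Hogancamp \cite{GH}, and an approach to the regular duality through curved complexes has been announced by Hogancamp and Makisumi. The role of Soergel's functor $\mathbb V$ will be played by $\varepsilon$, which exists for every $W$.

A prime denotes the constructions of Section~2 for the dual realization, \emph{with left and right exchanged}. Thus $R'=\Sym(V)$, and morphisms in $\cS'_J$ are right $R'$-linear and respect the cosets in $W_J\backslash W$. The quotient $\cP'^{\,I}_J$ kills the right action of $R'_+$ and the objects $MB'_s$ with $s\in I$. Reversing words turns these categories into the unmirrored ones. The standard objects $\Delta'_x$ of $\cD'^{\,I}_J$ are again indexed by $\Lambda_I^J$.

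Consider finite sums of formal products $(B\boxtimes N)[n]$. Here $B\in\cS$, and $N$ is an evenly graded $R'$-bimodule that is free of finite rank on the right. Morphisms are given by $\Hom^\bullet(B,B_1)\otimes_k\Hom^\bullet(N,N_1)$, where a bimodule map of degree $j$ counts as a map into the shift $\la j\ra$. A map into the shift $[n](m)$ has \emph{total degree} $n+m$, and signs are governed by $n$.

Let $\xi_i$ and $\eta_i$ be dual bases of $V^*$ and $V$. A \emph{curved complex} is such a sum $X$ with a map $d:X\to X[1]$ satisfying
$$d^2=\omega:=\sum_i(\xi_i^l\eta_i^l-\xi_i^r\eta_i^r).$$
Curved complexes form a DG category $\cE$. It is monoidal for the tensor product over $R$ and $R'$, because the curvatures telescope. The unit is $\mathbf 1=R\boxtimes R'$.

Let $R'_w$ be $R'$ with the right action twisted by $w$, and put $N_s=R'\otimes_{R'^s}R'$. Choose $\varpi'\in V$ with $\la\alpha_s,\varpi'\ra=1$. Define bimodule maps
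$$p:N_s\to R'_s,\quad a\otimes b\mapsto a\,s(b),\qquad\qquad i:R'_s\to N_s,\quad 1\mapsto\varpi'\otimes1-1\otimes\varpi' .$$
Then $pi=\alpha_s^\vee$. By \eqref{cmu} and its analogue for $N_s$, the curvature $\omega$ acts on $B_s\boxtimes R'_s$, $R\boxtimes R'_s$ and $R\boxtimes N_s$ as $c\mu\boxtimes\alpha_s^\vee$, $\mu c\boxtimes\alpha_s^\vee$ and $\mu c\boxtimes ip$ respectively. So we have curved complexes
\begin{align*}
\hD_s&=(B_s\oplus R\la-1\ra)\boxtimes R'_s,& d&=\mu\boxtimes1+c\boxtimes\alpha_s^\vee,\\
\hN_s&=(B_s\oplus R\la1\ra)\boxtimes R'_s,& d&=\mu\boxtimes\alpha_s^\vee+c\boxtimes1,\\
\Theta_s&=(B_s\boxtimes R'_s)\oplus(R\boxtimes N_s)\la1\ra,& d&=\mu\boxtimes i+c\boxtimes p .
\end{align*}
Since $\operatorname{coker}i\cong R'$ and $\ker p\cong R'(-2)$, there are termwise exact sequences
\begin{equation}\label{ses}
0\to\hD_s\to\Theta_s\to\mathbf1\la1\ra\to0,\qquad 0\to\mathbf1\la-1\ra\to\Theta_s\to\hN_s\to0 .
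\end{equation}
They have the shape of \eqref{tri}, with $\la1\ra$ in place of $(1)$. Put $\Theta_{\ul w}=\Theta_{s_1}\cdots\Theta_{s_n}$.

\begin{Lemma}\label{pert}
Let $C=\ol C\otimes_kR'$ be a bigraded complex with $R'$-linear differential, where $\ol C$ is bounded in the cohomological degree. Suppose that the cohomology of the reduction $\ol C=C\otimes_{R'}k$ is $k$-free and lies in even total degrees. Then $H(C)$ is $R'$-free, and $H(C)\otimes_{R'}k=H(\ol C)$.
\end{Lemma}

\begin{proof}
The filtration by powers of $R'_+$ is finite in each bidegree. Its spectral sequence starts with $H(\ol C)\otimes R'$. It degenerates, because $R'$ has total degree $0$ and the differentials have total degree $1$.
\end{proof}

Take two products of objects $\hD_s,\hN_s$ that represent the same element of the braid group. All their terms have the form $B\boxtimes R'_w$ for one $w$. Their reductions are isomorphic invertible objects of $K^b(\cS)$, so they have $\Hom^\bb\cong R$. By Lemma~\ref{pert}, morphisms of bidegree zero lift uniquely, so the two products are homotopy equivalent in $\cE$. In particular $\hD_s$ and $\hN_s$ are mutually inverse, and $\hD_x$, $\hN_x$ are defined for $x\in W$.

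Let $\cN^J$ be the DG category of curved complexes with terms $B\boxtimes N$, where now $B\in\cP_\emptyset^J$ and $N$ is a free right $R'$-module of finite rank, and with curvature $-\sum\xi_i^r\eta_i$. Forgetting the left action of $R'$ gives a functor $\cE\to\cN^J$. Reduction $X\mapsto\ol X=X\otimes_{R'}k$ gives a functor $H^0\cN^J\to\cD_\emptyset^J$.

We may apply $\varepsilon$ to the terms of an object of $\cN^J$. The result is a complex of right $R'$-modules. For $\Theta_{\ul w}$ only one term survives, and $\varepsilon(\Theta_{\ul w})=B'_{\ul w}$.

\begin{Lemma}\label{struktur}
The module $\Hom^\bb_{\cN^J}(\Theta_{\ul w},\Theta_{\ul v})$ lies in total degree $0$, and $\varepsilon$ maps it isomorphically onto $\Hom^\bullet_{\cS'_J}(B'_{\ul w},B'_{\ul v})$. Its reduction is $\Hom^\bb(\ol\Theta_{\ul w},\ol\Theta_{\ul v})$.
\end{Lemma}

\begin{proof}
We first compare ranks. The sequences \eqref{ses}, multiplied on both sides by objects of $\cE$, split termwise over the right action of $R'$. So they give triangles in $H^0\cN^J$. The recursion of Lemma~\ref{hybrid}, for the empty subset, now filters $\Theta_{\ul w}$ by objects $\hD_x\la m\ra$ and by objects $\hN_x\la-m\ra$. The same recursion filters $B'_{\ul w}$ by $\Delta'_x(m)$ and by $\nabla'_x(-m)$, with the same list of pairs $(x,m)$.

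The rule \eqref{redJ} holds for $\hD$ and $\hN$ in $\cN^J$, and it matches the rule \eqref{redI} in $K^b(\cS'_J)$. So we may take all $x$ in ${}^JW$. For such $x,y$, Lemmas~\ref{orth} and~\ref{pert} give $\Hom^\bb(\hD_x,\hN_y)=\delta_{xy}R'$. Comparing with Lemma~\ref{rouq}, we see that $H:=\Hom^\bb(\Theta_{\ul w},\Theta_{\ul v})$ lies in total degree $0$, and that $H$ and $H':=\Hom^\bullet_{\cS'_J}(B'_{\ul w},B'_{\ul v})$ are free of the same graded rank. The reduced filtrations show that $\Hom^\bb(\ol\Theta_{\ul w},\ol\Theta_{\ul v})$ is $k$-free and of total degree $0$. So Lemma~\ref{pert} gives the last assertion.

Let $\mathfrak p$ be a prime of $k$, and let $K$ be the fraction field of $R'/\mathfrak pR'$. By surjectivity of the $\alpha_s^\vee$, all the $w\alpha_s^\vee$ are nonzero in $K$. Extend the scalars of $\cN^J$ from $R'$ to $K$, and ignore the shifts $\la m\ra$. Graded by total degree, the Hom complexes computed above are bounded complexes of free modules with free cohomology. So their cohomology commutes with this base change.

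The maps $\mathbf1\oplus\hD_s\to\Theta_s$ and $\hD_s\to\Theta_s\to\hN_s$ become termwise bijective over $K$, and so do products of such maps. Hence over $K$ the object $\Theta_{\ul w}$ is the direct sum, over the subwords of $\ul w$, of the corresponding products of the $\hD_s$. Under $\varepsilon$ this becomes the decomposition of $B'_{\ul w}\otimes K$ into labelled lines. A summand with label in $W_Jx$, where $x\in{}^JW$, is isomorphic over $K$ to both $\hD_x$ and $\hN_x$.

So the morphisms between two summands vanish if their cosets differ. Otherwise they form a line spanned by an isomorphism, which $\varepsilon$ cannot kill. Thus $\varepsilon$ is injective on $H\otimes K$, and its image respects the cosets.

Taking $\mathfrak p=0$, we find that $\varepsilon$ maps $H$ into $H'$. Taking $\mathfrak p$ maximal, we find that $H/\mathfrak pH\to H'/\mathfrak pH'$ is injective. In each degree $H$ and $H'$ are free $k$-modules of the same finite rank, so the determinant of $H\to H'$ is a unit.
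\end{proof}

Inverting $\varepsilon$ and reducing, we obtain a fully faithful functor
$$\Phi_J:\cP'^{\,\emptyset}_J\to\cD_\emptyset^J,\qquad B'_{\ul w}(m)\mapsto\ol\Theta_{\ul w}\la m\ra,$$
with $\Hom(\Phi_JM,\Phi_JN[n])=0$ for $n\ne0$. Since $\varepsilon$ factors through $\cN^J\to\cN^{J_1}$ for $J\subset J_1$, we have
\begin{equation}\label{strict}
\tau\,\Phi_J=\Phi_{J_1}T' .
\end{equation}

We extend functors to complexes by the following standard principle. From now on, functors between homotopy categories are quasi-functors of the DG categories of complexes \cite{Ke}.

\begin{Lemma}\label{ext}
Let $\cA$, $\mathcal B$ be additive $k$-linear categories, and let $F:\cA\to K^b(\mathcal B)$ be a $k$-linear functor with $\Hom(FM,FN[n])=0$ for $n<0$. Then $F$ extends to a quasi-functor $K^b(\cA)\to K^b(\mathcal B)$, uniquely up to isomorphism.
\end{Lemma}

\begin{proof}
The DG category of bounded complexes over $\cA$ is the pretriangulated hull of $\cA$. So it suffices to lift $F$ uniquely to a quasi-functor $\cA\to\mathcal T$, where $\mathcal T$ is the full DG subcategory on the objects $FM$. As $\cA$ lies in degree $0$, quasi-functors $\cA\to\mathcal T$ factor uniquely through the truncation $\mathcal T^{\le0}$. By hypothesis $\mathcal T^{\le0}\to H^0\mathcal T$ is a quasi-equivalence.
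\end{proof}

\begin{Thm}\label{onesided}
The functor $\Phi_J$ extends to an equivalence $\kappa_J:\cD'^{\,\emptyset}_J\to\cD_\emptyset^J$ with $\kappa_J\circ(1)\cong\la1\ra\circ\kappa_J$. For $x\in{}^JW$ it takes $\Delta'_x$ to $\Delta_x$ and $\nabla'_x$ to $\nabla_x$.
\end{Thm}

\begin{proof}
Lemma~\ref{ext} gives $\kappa_J$ and the rule for shifts. It is fully faithful because it is so on the generators $B'_{\ul w}(m)[n]$.

On either side, let $\cD_{<n}$ be the triangulated subcategory generated by the shifts of the objects attached to words of length $<n$. It is also generated by the shifts of the $\Delta_y$, or of the $\nabla_y$, with $y\in{}^JW$ and $\ell(y)<n$.

Let $x\in{}^JW$ have length $n$. By the filtrations above, $\ol\Theta_{\ul x}$ is isomorphic modulo $\cD_{<n}$ to $\Delta_x$ and to $\nabla_x$. Likewise $B'_{\ul x}$ is isomorphic modulo $\cD'_{<n}$ to $\Delta'_x$ and to $\nabla'_x$. By induction $\kappa_J$ maps $\cD'_{<n}$ onto $\cD_{<n}$ for all $n$, so it is an equivalence. The objects $\kappa_J\Delta'_x$ and $\Delta_x$ are left orthogonal to $\cD_{<n}$ and isomorphic modulo $\cD_{<n}$. Hence they are isomorphic. The same argument with right orthogonals applies to $\nabla_x$.
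\end{proof}

\section{Translation and Zuckerman functors}

We now let $I$ be arbitrary. The first step is to see which objects the translation functor kills.

\begin{Lemma}\label{kill}
If $s\in I$ and $X\in\cE$, then $\ol{X\Theta_s}=0$ in $\cD_I^J$.
\end{Lemma}

\begin{proof}
In $\cS_I$ we have $B_s=R(1\otimes1)\oplus Rc(1)$. The maps $i$ and $p$ reduce to an exact sequence $0\to k\to N_s\otimes_{R'}k\to k\to0$ of left $R'$-modules. So $R(1\otimes1)\boxtimes k$ and $R\boxtimes i(k)$ span a subcomplex of $\Theta_s\otimes_{R'}k$, on which $d=\mu\boxtimes i$ is an isomorphism between the two terms. On the quotient, $d=c\boxtimes p$ is an isomorphism between the two terms. Multiplying by $X$, we see that $\ol{X\Theta_s}$ is a termwise split extension of two cones of isomorphisms.
\end{proof}

Consider $F=T\kappa_J:\cD'^{\,\emptyset}_J\to\cD_I^J$. By Lemma~\ref{kill} it kills every complex whose terms have the form $MB'_s$ with $s\in I$. In particular its restriction to $\cP'^{\,\emptyset}_J$ factors through $\cP'^{\,I}_J$.

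By the mirror images of Lemma~\ref{hybrid} and \eqref{redI}, each $B'_{\ul w}$ is filtered in $\cD'^{\,\emptyset}_J$ by such complexes and by objects $\Delta'_x(m)$ with $x\in{}^JW\cap W^I$. So by Theorem~\ref{onesided} and \eqref{nonreg}, $F(B'_{\ul w})$ is filtered by objects $\Delta_x\la m\ra$ with $x\in\Lambda_I^J$. In the same way it is filtered by objects $\nabla_x\la m\ra$. Lemma~\ref{orth} now gives
$$\Hom(FM,FN[n])=0\qquad\text{for }n\neq0\text{ and }M,N\in\cP'^{\,\emptyset}_J .$$
Hence Lemma~\ref{ext} provides a functor $\kappa_{I,J}:\cD'^{\,I}_J\to\cD_I^J$ with $\kappa_{I,J}\,\tau'\cong T\kappa_J$. We can now prove the main result.

\begin{Thm}\label{main}
For all $I,J\subset S$, the functor $\kappa_{I,J}:\cD'^{\,I}_J\to\cD_I^J$ is an equivalence of triangulated categories. It satisfies
$$\kappa_{I,J}(M(1))\cong\kappa_{I,J}(M)[1](-1),\qquad \kappa_{I,J}\Delta'_x\cong\Delta_x,\qquad \kappa_{I,J}\nabla'_x\cong\nabla_x\qquad(x\in\Lambda_I^J).$$
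These equivalences interchange the translation and Zuckerman functors: for all $I\subset I_1$ and $J\subset J_1$, the diagrams
$$
\begin{CD}
\cD'^{\,I}_J @>{\kappa_{I,J}}>> \cD_I^J\\
@V{T'}VV @VV{\tau}V\\
\cD'^{\,I}_{J_1} @>{\kappa_{I,J_1}}>> \cD_I^{J_1}
\end{CD}
\qquad\qquad
\begin{CD}
\cD'^{\,I}_J @>{\kappa_{I,J}}>> \cD_I^J\\
@V{\tau'}VV @VV{T}V\\
\cD'^{\,I_1}_{J} @>{\kappa_{I_1,J}}>> \cD_{I_1}^{J}
\end{CD}
$$
commute up to isomorphism.
\end{Thm}

\begin{proof}
The rule for shifts follows from Lemma~\ref{ext}. By Theorem~\ref{onesided}, $\kappa_J$ takes $\varphi'_x$ to a generator of $\Hom(\Delta_x,\nabla_x)$, that is, to a unit multiple of $\varphi_x$. Since $\kappa_{I,J}\tau'\cong T\kappa_J$, the functor $\kappa_{I,J}$ takes $\Delta'_x$, $\nabla'_x$, $\varphi'_x$ to $\Delta_x$, $\nabla_x$ and a unit multiple of $\varphi_x$. By Lemma~\ref{orth} on both sides, it is bijective on every $\Hom^\bb(\Delta'_x,\nabla'_y)$. Each of the two categories is generated by the shifts of its standard objects, and also by those of its costandard objects. So $\kappa_{I,J}$ is fully faithful and essentially surjective.

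On $\cP'^{\,I}_J$ the functor $\kappa_{I,J}$ is induced by $T\Phi_J$. So on this subcategory the left diagram commutes by \eqref{strict}, and the right one by construction. The uniqueness in Lemma~\ref{ext} extends both isomorphisms to complexes.
\end{proof}

Since the horizontal arrows are equivalences, they also match the adjoints of the vertical arrows whenever these exist, all composites of these functors, and all natural transformations between such composites.

\section{The Koszul property}

In this section $k=\RR$. We take $V$ such that the $\alpha_s$ are linearly independent, the $\alpha_s^\vee$ are linearly independent, and $\la\alpha_s,\alpha_t^\vee\ra=-2\cos(\pi/m_{st})$. Such a realization exists for every $W$. We fix $I$ and work in the Karoubi envelope of $\cS_I$.

For $x\in W^I$, let $\Gamma_{\le x}$ and $\Gamma_{<x}$ be the functors $\Gamma_Y$ for the union $Y$ of the cosets $yW_I$ with $y\in W^I$ and $y\le x$, respectively $y<x$. These sets are lower. By Lemma~\ref{basis}, $\Gamma_{\le x}M$ is a direct summand of the $R$-module $M$, and $E_x^IM=\Gamma_{\le x}M/\Gamma_{<x}M$ is free. By the proof of Lemma~\ref{rouq}, $E^I_x\nabla_y\simeq\delta_{xy}R(\ell(x))$ for $x,y\in W^I$. Put
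$$\ch_xM=v^{\ell(x)}\grk E_x^IM\in\mathbb N[v^{\pm1}],\qquad\text{where }\grk R(-j)=v^j .$$

Let $(h_x)_{x\in W^I}$ be the standard basis of the spherical module of the Hecke algebra, normalized as in \cite[\S3]{So2}, and put $\ch M=\sum\ch_x(M)h_x$. Call $s$ an \emph{ascent} of $x$ if $sx>x$ and $sx\in W^I$. The Kazhdan--Lusztig generator $b_s$ sends $h_x$ to $h_{sx}+vh_x$ if $s$ is an ascent, to $h_{sx}+v^{-1}h_x$ if $sx<x$, and to $(v+v^{-1})h_x$ otherwise.

Call an object \emph{balanced} if its class in the split Grothendieck group is an integral combination of unshifted objects $B_{\ul w}$. For balanced $M$ and $N$, the element $\ch M$ is self-dual, and
\begin{equation}\label{hom}
\begin{gathered}
\ch(B_sM)=b_s\ch M,\qquad \grk\Hom^\bullet(M,\nabla_x)=\ch_xM,\\
\grk\Hom^\bullet(M,N)=\sum_x\ch_xM\cdot\ch_xN .
\end{gathered}
\end{equation}
Indeed, for the $B_{\ul w}$ this follows from Lemma~\ref{rouq}, Lemma~\ref{hybrid} with $J=\emptyset$, and \eqref{redI}. It extends by additivity.

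We also need that for $x\in W^I$ and every object $N$,
\begin{equation}\label{surj}
\Hom^\bullet(B_{\ul x},N)\to\Hom^\bullet_R(E^I_xB_{\ul x},E_x^IN)\quad\text{is surjective.}
\end{equation}
To see this, note that $E_x^I\Delta_x=E_x^IB_{\ul x}=R(\ell(x))$. The map $\Hom^\bb(\Delta_x,X)\to\Hom^\bb(E^I_x\Delta_x,E^I_xX)$ is bijective for all $X=\nabla_y$, hence for $X=N$. Every chain map $\Delta_x\to N$ is given by a map $B_{\ul x}\to N$, which proves \eqref{surj}.

A \emph{form} on $M$ is a perfect, symmetric, graded, $R$-bilinear pairing for which the parts of $Q\otimes_RM$ belonging to different cosets are orthogonal. The adjoint $f^*$ of a morphism is then a morphism. We give $B_sM=R\otimes_{R^s}M(1)$ the form
$$\la a\otimes m,\,a_1\otimes m_1\ra=aa_1\,\partial_s\la m,m_1\ra,\qquad \partial_s=(1-s)/\alpha_s .$$
For this form $\mu^*=c$ and $(1\otimes f)^*=1\otimes f^*$.

Choose $\lambda\in V^*$ with $\la\lambda,\alpha_s^\vee\ra$ zero for $s\in I$ and positive for $s\notin I$. Right multiplication by $\lambda$ acts on the part belonging to $xW_I$ as left multiplication by $x\lambda$. So it is a self-adjoint operator $L$ that commutes with all morphisms. From now on we put $\ol M=\RR\otimes_RM$.

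We say that $(\ol M,L)$ satisfies $\mathrm{HR}(n)$ if three conditions hold:
\begin{itemize}
\item $\ol M$ lives in degrees congruent to $n$ modulo $2$;
\item each $L^i:\ol M^{-i}\to\ol M^i$ is bijective (\emph{hard Lefschetz});
\item $(-1)^{(n-i)/2}\la b,L^ib\ra>0$ for all nonzero $b\in\ol M^{-i}$ with $L^{i+1}b=0$ (such $b$ are \emph{primitive}).
\end{itemize}
We use two standard facts. In a connected continuous family of operators with hard Lefschetz, $\mathrm{HR}(n)$ holds everywhere if it holds somewhere. Tensoring with the cohomology of $\mathbb P^1$ turns $\mathrm{HR}(n)$ into $\mathrm{HR}(n+1)$.

The next proof follows the plan of Elias and Williamson \cite{EW}, which rests on ideas of de Cataldo and Migliorini \cite{dCM}. The deformation $L_\zeta$, its factorization and the embedding in Step~4 are taken from \cite{EW}. We carry statement (c) through the induction in place of their analysis of minimal Rouquier complexes.

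\begin{Thm}\label{hodge}
For each $x\in W^I$ there are a reduced word $\ul x$, a balanced summand $M_x$ of $B_{\ul x}$ containing $1_x:=1_{\ul x}$, and a form on $M_x$, such that:
\begin{enumerate}
\item[(a)] $\ch_xM_x=1$, and $\ch_yM_x\in v\mathbb N[v]$ for $y\ne x$;
\item[(b)] $(\ol M_x,L)$ satisfies $\mathrm{HR}(\ell(x))$;
\item[(c)] there is a morphism $d:M_x\to C(1)$ with $d^*d=L-x\lambda$, where $C$ is polarized of weight $\ell(x)-1$.
\end{enumerate}
Here \emph{polarized of weight} $n$ means an orthogonal sum of objects $M_z$ with $n-\ell(z)\in2\mathbb N$, the form on $M_z$ being multiplied by $(-1)^{(n-\ell(z))/2}$.
\end{Thm}

\begin{proof}
Take $M_e=R$ and $C=0$. Suppose that the $M_z$ with $\ell(z)\le n$ have been constructed. By \eqref{hom} and (a), there are no morphisms of negative degree between them, and $\Hom(M_y,M_z)=\delta_{yz}\RR$. Let $\ell(x)\le n$ and $s\in S$, and put $N=B_sM_x$. On every object $B_sM$ put $L_\zeta=L+\zeta c\mu$. In Steps 1--3 we show, by induction on $\ell(x)$:
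\begin{itemize}
\item[$(*)$] $(\ol N,L_\zeta)$ satisfies $\mathrm{HR}(\ell(x)+1)$ for $\zeta>0$, and also for $\zeta=0$ if $s$ is an ascent of $x$.
\end{itemize}

\emph{Step 1: large $\zeta$.} The sequence
\begin{equation}\label{pone}
0\to\ol M_x(-1)\xrightarrow{c}\ol N\xrightarrow{\mu}\ol M_x(1)\to0
\end{equation}
is exact, and the image of $c$ is isotropic. Choose a graded isotropic complement. This identifies $\ol N$, with its form, with $\ol M_x\otimes H^*(\mathbb P^1)$. The operator $L_\zeta$ becomes $\left(\begin{smallmatrix}L&0\\ \zeta+U&L\end{smallmatrix}\right)$ for some $U$ independent of $\zeta$. Rescaling the second summand multiplies the form by $\zeta$ and replaces $\zeta+U$ by $1+U/\zeta$. As $\mathrm{HR}$ is an open condition, $(*)$ holds for $\zeta\gg0$. If $U=0$, it holds for all $\zeta>0$.

\emph{Step 2: $s$ is not an ascent.} Then $N=\Gamma_{\le x}N$, by the lifting property of the Bruhat order. By \eqref{surj} there is $\phi:M_x(1)\to N$ with $\phi(1_x)=1\otimes1_x$ in $E_x^IN$. The scalar $\mu\phi$ acts as $1$ on $E^I_xM_x$. So $\mu\phi=1$ and $\phi^*c=1$, while $\phi^*\phi=0$ for degree reasons. Hence
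\begin{equation}\label{split}
(\phi,c):M_x(1)\oplus M_x(-1)\to N
\end{equation}
is split injective, and it is an isomorphism by rank. The first summand is isotropic and stable under $L$. So we may take $U=0$, and $(*)$ follows.

\emph{Step 3: $s$ is an ascent.} Then $x^{-1}\alpha_s^\vee$ is a positive coroot that does not belong to $W_I$. So $\gamma=\la x\lambda,\alpha_s^\vee\ra>0$. For $\zeta\geq0$ put
$$D=(1\otimes d,\ \sqrt{\gamma+\zeta}\,\mu):N\to(B_sC\oplus M_x)(1).$$
By (c) and \eqref{cmu},
\begin{equation}\label{factor}
D^*D=L_\zeta-sx\lambda .
\end{equation}
Modulo $R_+$, the map $D$ intertwines $L_\zeta$ with $\widetilde L=L_\zeta\oplus L$.

Let $i\ge1$ and $b\in\ol N^{-i}$ with $L_\zeta^ib=0$. Then $Db$ is primitive of degree $1-i$, and $\la Db,\widetilde L^{i-1}Db\ra=0$ by \eqref{factor}. If $\zeta>0$, all summands of the target satisfy $\mathrm{HR}(\ell(x))$ by induction, so $Db=0$.

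If $\zeta=0$, we must treat separately the summands $B_sM_z$ of $B_sC$ for which $s$ is not an ascent of $z$. Decompose such a summand by \eqref{split}. The component of $Db$ in $\ol M_z(-1)$ lies in $\ol M_z^{-i}$ and is killed by $L^i$, so it is zero. The other component lies in an isotropic $L$-stable summand. So these $B_sM_z$ contribute nothing to $\la Db,\widetilde L^{i-1}Db\ra$. The remaining summands satisfy $\mathrm{HR}(\ell(x))$, so the components of $Db$ in them vanish.

In both cases $\mu b=0$. By \eqref{pone}, $b=c(b_1)$ with $b_1\in\ol M_x^{-i-1}$ and $L^ib_1=0$. So $b_1=0$ by (b). This proves hard Lefschetz for all $\zeta\ge0$, and $(*)$ follows from Step~1.

\emph{Step 4: decomposition.} Let $s$ be an ascent of $x$. Then $\ch N=b_s\ch M_x$ has coefficients in $\mathbb N[v]$. Let $\ell(y)\le n$, and let $a_y$ be the constant term of $\ch_yN$. The module $E_y^IN$ lives in degrees $\ge-\ell(y)$, and its part of degree $-\ell(y)$ has dimension $a_y$. By \eqref{hom}, $\Hom(M_y,N)$ also has dimension $a_y$. So by \eqref{surj}, the map $f\mapsto f(1_y)$ is a bijection between these two spaces.

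If $f(1_y)\in R_+N$, then $f(1_y)\in R_+\Gamma_{\le y}N$, since $\Gamma_{\le y}N$ is a direct summand. Its class in $E_y^IN$ then vanishes for degree reasons, so $f=0$. Thus $f\mapsto f(1_y)$ embeds $\Hom(M_y,N)$ in $\ol N^{-\ell(y)}$. The image is primitive, because $\ol M_y$ vanishes above degree $\ell(y)$. Moreover
$$\la f(1_y),L^{\ell(y)}f(1_y)\ra=(f^*f)\,\la1_y,L^{\ell(y)}1_y\ra ,$$
and the last factor is positive. By $(*)$, the form $(f,g)\mapsto f^*g\in\RR$ is definite of sign $(-1)^{(\ell(x)+1-\ell(y))/2}$.

Hence $N$ is the orthogonal sum of a polarized object $\bigoplus_yM_y^{\oplus a_y}$ of weight $\ell(x)+1$ and a balanced complement $N_0$. We have $\ch_yN_0\in v\mathbb N[v]$ for $\ell(y)\le n$. If $\ell(x)<n$, then $\End(N_0)=0$ by \eqref{hom}, so $N$ is itself polarized.

\emph{Step 5: the new objects.} Write each element of $W^I$ of length $n+1$ as $sx$, with $s$ an ascent of $x\in W^I$, and put $M_{sx}=N_0$. This summand contains $1\otimes1_x$ for degree reasons. It satisfies (a) by Step~4 and (b) by $(*)$.

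For (c), restrict $D$, with $\zeta=0$, to $M_{sx}$. Consider a summand $M_z$ of $C$ for which $s$ is not an ascent. The component of $D$ in $B_sM_z(1)=M_z(2)\oplus M_z$ lands in the isotropic summand $M_z(2)$, because $\Hom(M_{sx},M_z)=0$ by (a) and \eqref{hom}. So we may discard it without changing $D^*D$. The remaining summands of $B_sC\oplus M_x$ form a polarized object of weight $n$ by Step~4. Now \eqref{factor} gives (c).
\end{proof}

By (a) and self-duality, $\ch M_x$ is the Kazhdan--Lusztig basis element of the spherical module. In terms of Deodhar's polynomials \cite{De}, this says that $\ch_yM_x=v^{\ell(x)-\ell(y)}P_{y,x}^{I,-1}(v^{-2})$; see \cite[\S3]{So2}.

\begin{Corollary}
For every Coxeter system $(W,S)$ and every $I\subset S$, the polynomials $P^{I,-1}_{y,x}$ have nonnegative coefficients.
\end{Corollary}

By Steps 2 and 4, every $B_{\ul w}$ is a sum of shifts of the $M_x$, and every $M_x$ is isomorphic to an object of $K^b(\cS_I)$. So passing to Karoubi envelopes does not change our homotopy categories.

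\begin{Lemma}\label{linear}
For $x\in W^I$, the objects $\Delta_x$ and $\nabla_x$ are isomorphic to complexes with $M_x$ in degree $0$, and with a sum of objects $M_y(n)$, $\ell(y)<\ell(x)$, in each degree $n\ne0$.
\end{Lemma}

\begin{proof}
Taking adjoints exchanges $\Delta_x$ and $\nabla_x$, so we treat $\Delta_x$. Let $C^\bullet$ be its minimal complex, which lives in degrees $\geq0$. Let $M_y(j)$ be a summand of $C^n$.

The complex $\Delta_sM_z$ is isomorphic to $M_z(-1)$ if $s$ is not an ascent of $z$. Otherwise it is $[B_sM_z\to M_z(1)]$ with $B_sM_z$ polarized. So $j\le n$, by induction on $\ell(x)$.

The nonzero map $M_y(j)\to\nabla_y(j)$ defines an element of the complex $\Hom(C^\bullet,\nabla_y(j))$. It is not a boundary, since the differential of $C^\bullet$ has components of positive degree, and no $\Hom^\bullet(M_z,\nabla_y)$ has elements of negative degree. By Lemma~\ref{rouq} it is therefore not a cycle, unless $y=x$ and $n=j=0$. So outside this case $C^{n-1}$ has a summand $M_z(j_1)$ with $j_1<j$. Hence $C^0=M_x$, and $j\ge n$ by induction on $n$. Finally, for $n>0$ the term $C^n$ is a summand of a sum of shifts of objects $B_{\ul w}$ with $\ul w$ shorter than $\ul x$.
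\end{proof}

If $x\in W^I\setminus\Lambda_I^J$, then some $s\in J$ is not an ascent of $x$, so $M_x=0$ in $\cD_I^J$ by \eqref{split}. Fix $n$. Let $M\in\cD_I^J$ be the sum of the $M_x$ with $x\in\Lambda_I^J$ and $\ell(x)\le n$, and put $A_I^J(n)=\End^\bullet(M)$.

\begin{Thm}\label{koszul}
For all $W$, $I$, $J$ and $n$, the algebra $A_I^J(n)$ is quasi-hereditary and Koszul.
\end{Thm}

\begin{proof}
The algebra is finite dimensional. By Theorem~\ref{hodge}(a) and \eqref{hom} it is nonnegatively graded and semisimple in degree $0$. By Lemma~\ref{orth}, $\Hom^\bullet(M,\nabla_x[i])=0$ for $i\neq0$. So Lemma~\ref{linear} gives a linear projective resolution of the right module $\Hom^\bullet(M,\nabla_x)$, whose higher terms are indexed by elements shorter than $x$. By Lemma~\ref{orth} again, the simple module indexed by $x$ occurs once in this module, and the other composition factors are indexed by longer elements.

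Thus these are the standard modules for the order by decreasing length. They filter the projective generator $\bigoplus_x\Hom^\bullet(M,B_{\ul x})$, so the algebra is quasi-hereditary. The same argument applies to the left modules $\Hom^\bullet(\Delta_x,M)$. A quasi-hereditary algebra whose left and right standard modules have linear projective resolutions is Koszul \cite{ADL}.
\end{proof}

Finally let $W$ be finite, with longest element $w_0$, and put $J^*=w_0Jw_0$. Write $A_I^J=A_I^J(\ell(w_0))$. By Theorem~\ref{koszul}, $\cD_I^J$ is the bounded derived category of finite dimensional graded right $A_I^J$-modules. We twist $\kappa_{I,J}$ by a Ringel duality to bring it into the form used in \cite{BGS,Ba,RH}.

Consider the functor $\cS_I\to\cD_I^{J^*}$ given by $N\mapsto\Delta_{w_0}N$. It kills $R_+$, because $\End^\bb(\Delta_{w_0})=R$. It kills the objects $B_sN$ with $s\in J$, by \eqref{conj}. So it factors through $\cP_I^J$.

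For $x\in\Lambda_I^J$ we have $w_0x=w_{J^*}\tilde xw_I$, where the lengths add, $w_{J^*}$ and $w_I$ are the longest elements, and $x\mapsto\tilde x$ is a bijection $\Lambda_I^J\to\Lambda_I^{J^*}$. By \eqref{redI} and \eqref{redJ},
\begin{equation}\label{ringel}
\Delta_{w_0}\nabla_x\cong\Delta_{w_0x}\cong\sigma\Delta_{\tilde x},\qquad\text{where }\sigma=(-\ell(w_I))\la-\ell(w_J)\ra .
\end{equation}
So the images of our functor are filtered by objects $\sigma\Delta_y(m)$. There are no morphisms of negative cohomological degree between these. Indeed, $\Delta_z$ lives in degrees $\geq0$, and $\Hom^\bullet(\Delta_y,B_{\ul w}[i])=0$ for $i\ne0$.

Lemma~\ref{ext} therefore gives a functor $\Omega:\cD_I^J\to\cD_I^{J^*}$, compatible with multiplication by $\Delta_{w_0}$ on $K^b(\cS_I)$. The same construction applies to $\nabla_{w_0}$. By the uniqueness in Lemma~\ref{ext}, the two functors are mutually inverse, and $\Omega$ commutes with $T$ and $\tau$.

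\begin{Thm}
Let $W$ be a finite Coxeter group. The equivalences $\mathbb K=\Omega\,\kappa_{I,J}:\cD'^{\,I}_J\to\cD_I^{J^*}$ satisfy $\mathbb K\,T'\cong\tau\,\mathbb K$ and $\mathbb K\,\tau'\cong T\,\mathbb K$. The functor $\sigma^{-1}\mathbb K$ takes the simple modules, suitably graded, to the indecomposable projectives. In particular $A_I^{J^*}$ is the Koszul dual of $A'^{\,I}_J$.
\end{Thm}

\begin{proof}
The first assertion follows from Theorem~\ref{main}. Put $G=\mathbb K^{-1}\sigma$ and $\mathsf L_y=G(M_y)$ for $y\in\Lambda_I^{J^*}$. By \eqref{ringel}, $G\Delta_{\tilde x}=\nabla'_x$, which is a module. Also $G^{-1}B'_{\ul w}$ is filtered by objects $\Delta_z\la m\ra$, so each $G\nabla_y$ is a module by Lemma~\ref{orth}.

Lemma~\ref{linear} gives triangles $C\to\Delta_y\to M_y\to$ and $M_y\to\nabla_y\to C_1\to$, where $C$ and $C_1$ are filtered by objects $M_z\la m\ra$ with $\ell(z)<\ell(y)$. By induction $GC$ and $GC_1$ are modules. So the cohomology of $\mathsf L_y$ lies in degrees $\{-1,0\}$ and also in degrees $\{0,1\}$. Thus $\mathsf L_y$ is a module. Moreover
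$$\Ext^i(\mathsf L_y,\mathsf L_z(m))=\Hom(M_y,M_z(-m)[m+i]).$$
This vanishes unless $m=-i$, and for $m=i=0$ it is $\delta_{yz}\RR$.

By \cite[1.2]{Ri}, the iterated extensions of pairwise orthogonal modules with scalar endomorphisms form an exact abelian subcategory, whose simple objects are the given modules. The $\mathsf L_y(m)$ generate the derived category, so here this subcategory contains every module. Hence the $\mathsf L_y(m)$ are all the simple modules, and the displayed formula identifies their Ext algebra with $A_I^{J^*}$.
\end{proof}

For a Weyl group and $I=J=\emptyset$, the isomorphism $\mathbb K\,T'\cong\tau\,\mathbb K$ is the duality of translation and Zuckerman functors of \cite{RH}.

\end{document}
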